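\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Countable invariant uniformization and reducibility to countable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

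\begin{abstract}
Kechris and Wolman characterized the smooth Borel equivalence relations by the existence of invariant Borel uniformizations. They conjectured that if one selects a countable subset of each section instead of a point, then the measure, category and $K_\sigma$ versions of this property each characterize reducibility to countable.

We prove the measure part of the conjecture for all Borel equivalence relations. We disprove the $K_\sigma$ part, and show that for Borel orbit equivalence relations the $K_\sigma$ property instead characterizes classifiability by countable structures. We prove the category part for every Borel equivalence relation that is reducible to an orbit equivalence relation; in general it remains open.

For the last result we show that a Borel equivalence relation classifiable by countable structures is either reducible to countable or Borel reduces $\E_0^\N$. This removes the invariant metric hypothesis from dichotomies of Hjorth--Kechris and Greb\'ik.
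\end{abstract}

\section{Introduction}

\subsection{Countable invariant uniformization}

Let $X,Y$ be Polish spaces and $E$ a Borel equivalence relation on $X$. A set $P\subseteq X\times Y$ is \textbf{$E$-invariant} if its section $P_x$ depends only on the class $[x]_E$. An \textbf{invariant countable uniformization} of $P$ is a Borel map $f\colon X\to Y^\N$ such that the set $\{f(x)_n:n\in\N\}$ is contained in $P_x$ and depends only on $[x]_E$. Consider the following properties of $E$, where $Y$ ranges over all Polish spaces.
\begin{enumerate}[label=(\alph*)]
\item $E$ is \textbf{reducible to countable}, that is, Borel reducible to a Borel equivalence relation with countable classes.
\item Every $E$-invariant Borel set whose sections all have positive measure, for some fixed Borel probability measure on $Y$, has an invariant countable uniformization.
\item The same holds for sets with non-meager sections.
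\item The same holds for sets with nonempty $K_\sigma$ sections.
\end{enumerate}
Following \cite{KW}, we call (b), (c), (d) \textbf{measure}, \textbf{category} and \textbf{$K_\sigma$ countable invariant uniformization}.

The main theorem of Kechris and Wolman \cite[Theorem 1.5]{KW} says that the single-valued analogue of each of (b), (c), (d) is equivalent to smoothness. They also showed that (a) implies (b), (c) and (d), and proposed the converses.

\begin{conj}[{\cite[Conjecture 1.15]{KW}}]\label{conj}
For Borel equivalence relations, (a), (b), (c) and (d) are equivalent.
\end{conj}

Let $\E_0$ and $\E_1$ be eventual equality on $2^\N$ and $(2^\N)^\N$, let $\E_0^\N$ be the countable power of $\E_0$, and let $\E_{ctble}$ be equality of the sets enumerated by elements of $(2^\N)^\N$. It is shown in \cite[Section 5]{KW} that (d) implies (a) for relations reducible to one with $K_\sigma$ classes, and that $\E_{ctble}$ fails (b) and (c). The cases left open there include (b) and (c) for $\E_1$, (d) for $\E_{ctble}$, and all three properties for $\E_0^\N$ and for turbulent actions. The results below decide all of these cases.

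\subsection{The measure case}

Our first result confirms the measure part of the conjecture, with no further hypothesis.

\begin{thm}\label{thm:measure}
Let $E$ be a Borel equivalence relation on a Polish space. Then the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $E$ is reducible to countable;
\item $E$ satisfies measure countable invariant uniformization.
\end{enumerate}
\end{thm}

The single-valued theorem of \cite{KW} uses the dichotomy of \cite{HKL} to reduce to $\E_0$. We know of no corresponding basis for the relations that are not reducible to countable, except in special classes \cite{KL,Hj05,CLM,dRM}. The proof of Theorem~\ref{thm:measure}, given in Section~\ref{sec:measure}, therefore constructs the counterexample to (b) from $E$ itself.

\subsection{The $K_\sigma$ case}

An \textbf{orbit equivalence relation} is one induced by a Borel action of a Polish group. A relation is \textbf{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in some countable language.

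\begin{thm}\label{thm:Ksigma}
Every Borel equivalence relation that is classifiable by countable structures satisfies $K_\sigma$ countable invariant uniformization. For Borel orbit equivalence relations the converse also holds.
\end{thm}

Thus $\E_0^\N$ and $\E_{ctble}$ satisfy (d) but not (a), and Conjecture~\ref{conj} is false as stated. We prove Theorem~\ref{thm:Ksigma} in Section~\ref{sec:Ksigma}.

\subsection{The category case}

\begin{thm}\label{thm:category}
Let $E$ be a Borel equivalence relation. Suppose that $E$ is Borel reducible to an orbit equivalence relation, or that $\E_1\le_B E$. Then (a), (b) and (c) are equivalent for $E$.
\end{thm}

The proof is in Section~\ref{sec:category}. According to a conjecture of Hjorth and Kechris \cite[Conjecture 1]{HK97} (see also \cite{KL}), every Borel equivalence relation satisfies one of these two hypotheses. We have not been able to remove them.

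\begin{prob}
Does (c) imply (a) for every Borel equivalence relation?
\end{prob}

The method of Section~\ref{sec:measure} cannot answer this. It finds a failure of (b) at a generic point of a fixed Polish space, whereas by the Kuratowski--Ulam theorem a set with comeager sections has a constant uniformization on a comeager set.

\subsection{A dichotomy for $\E_0^\N$}

Theorem~\ref{thm:category} relies on the following result, which we prove in Section~\ref{sec:dichotomy}.

\begin{thm}\label{thm:E3}
Let $E$ be a Borel equivalence relation that is classifiable by countable structures. Then exactly one of the following holds:
\begin{enumerate}[label=(\arabic*)]
\item $E$ is reducible to countable;
\item $\E_0^\N\le_B E$.
\end{enumerate}
\end{thm}

Hjorth and Kechris \cite{HK01} proved this for relations reducible to Borel orbit equivalence relations of closed subgroups of $S_\infty$ with a two-sided invariant metric. Greb\'ik \cite[Theorem 7.1]{Gr}, building on work of Miller, proved it for classifiable Borel orbit equivalence relations of any Polish group with such a metric. Together with Hjorth's turbulence dichotomy, Theorem~\ref{thm:E3} answers the basis problem of \cite[end of Section 6]{HK01} for relations reducible to orbit equivalence relations.

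\begin{cor}\label{cor:basis}
Let $E$ be a Borel equivalence relation that is reducible to an orbit equivalence relation but not to countable. Then $\E_0^\N$, or the orbit equivalence relation of some turbulent action, is Borel reducible to $E$.
\end{cor}

\subsection{Remarks on the methods}

We use the Gandy--Harrington topology as in \cite{HKL}. Lemma~\ref{lem:kernel} is the derivative argument of Solecki's covering theorem \cite{So94}. The idea of composing a relation that resists covering with its own inverse, in order to obtain a non-meager set, comes from work of Laczkovich \cite{La} and Solecki \cite{So09} on definable subgroups. The trees in Proposition~\ref{prop:avoid} are of the kind used in \cite{KST,CLM}. The hierarchy in Section~\ref{sec:dichotomy} is a variant of Deissler's rank \cite{De}, which Gao \cite{Ga} and Allison \cite{Al} have applied to closed subgroups of $S_\infty$. Claim~\ref{claim:neumann} is a version of B.~H.~Neumann's lemma.

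\section{Preliminaries}

A Borel map from a Borel subset of $X$ to a Polish space is \textbf{countable on classes} if it takes countably many values on each $E$-class. If $f$ is an invariant countable uniformization, then $x\mapsto f(x)_0$ is such a map. Besides standard results from \cite{Ke95}, we use the following.

\begin{enumerate}[label=(F\arabic*)]
\item Let $\pi$ be a Borel reduction of $E$ to a Borel equivalence relation $E'$, and let $P$ be an $E$-invariant Borel set as in (b), (c) or (d). Then there is an $E'$-invariant Borel set $Q$ of the same kind with $Q_{\pi(x)}=P_x$ for all $x$. In particular (b), (c) and (d) pass downward under $\le_B$ \cite[Lemmas 2.3 and 5.1, and the proof of the former]{KW}.
\item $E$ is reducible to countable iff there is a map $g$ on $X$, countable on classes, such that $g(x)=g(x')$ implies $xEx'$ \cite[Proposition 4.7]{CBER}. Hence $E$ is reducible to countable if it is so on each of countably many Borel sets covering $X$.
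\item If $g$ is countable on classes, then there are Borel maps $h_n$ such that, whenever $x\in\operatorname{dom}(g)$ and $xEz$, we have $g(x)=h_n(z)$ for some $n$ \cite[35.13, 18.10]{Ke95}.
\item If $p\colon K\to Z$ is a continuous open map of Polish spaces and $A\subseteq K$ is comeager, then $A\cap p^{-1}(z)$ is comeager in $p^{-1}(z)$ for comeager many $z$ \cite[Theorem A.1]{MT}.
\item If $E$ is Borel and classifiable by countable structures, then for some $\alpha<\omega_1$ it is Borel reducible to isomorphism of well-founded extensional structures $(\N,\in)$ of rank at most $\alpha$, and the latter relation is Borel. This follows from the Scott analysis and boundedness; see \cite{FS,HKL98}.
\item If a Borel action of a Polish group has a Borel orbit equivalence relation $E$, then either $E$ is classifiable by countable structures, or the orbit equivalence relation of a turbulent action is Borel reducible to $E$ \cite{Hj02}. (By \cite{BK} one may assume that the action is continuous.)
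\end{enumerate}

A continuous action of a Polish group $G$ on a Polish space is \textbf{turbulent} if all orbits are dense and meager and all local orbits are somewhere dense. For an open set $U\ni x$ and an open neighborhood $V$ of $1_G$, the \textbf{local orbit} $O(x,U,V)$ consists of the points reached from $x$ by finitely many steps from $V$ without leaving $U$.

\section{Measure countable invariant uniformization}\label{sec:measure}

\subsection{Reduction to Baire category}

\begin{prop}\label{prop:GH}
If a Borel equivalence relation is not reducible to countable, then it Borel reduces a Borel equivalence relation, on a nonempty Polish space, that is not reducible to countable on any non-meager Borel set.
\end{prop}

\begin{proof}
After relativizing, we may assume that the given relation $E$ is $\Delta^1_1$ on $\N^\N$. Call a $\Delta^1_1$ map $f\colon\N^\N\to\N^\N$ \emph{separating} if $f(x)=f(x')$ implies $xEx'$. Let $W$ be the union of the $\Delta^1_1$ sets $U$ for which some separating $f$ satisfies
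\[
x\in U\ \&\ xEz\implies f(x)\in\Delta^1_1(z).
\]
Then $W$ is $\Pi^1_1$, and $W\ne\N^\N$ by (F2). So $X=\{x\notin W:\omega_1^x=\omega_1^{CK}\}$ is nonempty and Polish in the Gandy--Harrington topology.

In this proof, \emph{generic} refers to the Gandy--Harrington topology on the relevant $\Sigma^1_1$ set of tuples. These spaces are Baire, and coordinate projections are continuous and open, so subtuples of generic tuples are generic. By (F3) and the Baire category theorem we have:
\begin{quote}
$(*)$ Let $g$ be countable on classes and defined on a comeager subset of a $\Sigma^1_1$ set $U$. Then every nonempty $\Sigma^1_1$ set $R\subseteq E\cap(U\times\N^\N)$ has a nonempty $\Sigma^1_1$ subset $e$ such that, for some Borel $h$, $g(x)=h(z)$ for generic $(x,z)\in e$.
\end{quote}
Suppose that $E$ is reducible to countable on a Borel set $B$ that is comeager in a nonempty $\Sigma^1_1$ set $U\subseteq X$. Fix $g$ on $B$ as in (F2).

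We first show that whenever $x\in U$ and $xEz$, some separating $f$ has $f(x)\in\Delta^1_1(z)$. Otherwise the counterexamples form a nonempty $\Sigma^1_1$ set. Take a subset $e$ of it as in $(*)$. Let $U_e$ be the first projection of $e$, and let $\sim$ be the $\Sigma^1_1$ equivalence relation generated by the pairs $x,x'$ with $(x,z),(x',z)\in e$ for some $z$.

Any two $E$-inequivalent points of $U_e$ are separated by a $\sim$-invariant $\Delta^1_1$ set. If not, take a generic pair $(x,x')$ in the $\Sigma^1_1$ set of counterexamples. Then $g(x)\neq g(x')$. Since $g$ is generically continuous, there are $\Sigma^1_1$ subsets $A\ni x$ and $A'\ni x'$ of $U_e$ whose generic points are sent by $g$ into disjoint open sets. No chain of $e$-edges joins $A$ to $A'$, because the chains of a given length form a $\Sigma^1_1$ set and $g$ is constant along a generic one. So $A$ and $A'$ are separated by a $\sim$-invariant $\Delta^1_1$ set, a contradiction.

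By $\Pi^1_1$ selection, a single $\Delta^1_1$ sequence of $\sim$-invariant sets separates all such pairs. By reflection it separates the $E$-inequivalent points of some $\Delta^1_1$ superset of $U_e$. Using this sequence on the superset and the identity off it, we get a separating $f$ that is $\sim$-invariant on $U_e$. For $(x,z)\in e$, the singleton $\{f(x)\}$ is then $\Sigma^1_1(z)$, so $f(x)\in\Delta^1_1(z)$. This contradicts the choice of $e$.

Next, by Jankov--von Neumann uniformization, choose a Baire measurable map $x\mapsto z(x)\in B$ with $g(z(x))=g(x)$ that depends only on $g(x)$. For every $x\in B\cap U$ there is a separating $f$ such that $f(x)$ is the real with some $\Delta^1_1(z(x))$-index $n$. The same $f$ and $n$ work on a Borel set $B'\subseteq B$ that is comeager in a nonempty $\Sigma^1_1$ set $U'\subseteq U$. On $B'$ the map $f$ is a function of $g$, so $f\res B'$ is countable on classes.

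Finally, $f(x)\in\Delta^1_1(z)$ whenever $x\in U'$ and $xEz$. Otherwise apply $(*)$ to $f\res B'$ and the set of counterexamples, obtaining $e$. The $\Sigma^1_1$ set of triples with $(x,z),(x',z)\in e$ and $f(x)\ne f(x')$ has no generic element, so it is empty. This again gives $f(x)\in\Delta^1_1(z)$ on $e$, a contradiction. By separation, $U'\subseteq W$, which is absurd.
\end{proof}

\subsection{Links}

Let $E$ be a Borel equivalence relation on a nonempty Polish space $X$. We compose binary relations from left to right, write $N(W)$ for the image of $W$ under $N$, and put
\[
N^*=\overline{NN^{-1}}=\overline{\{(x,x'):N(x)\cap N(x')\neq\emptyset\}}.
\]

A \textbf{link} is a nonempty Polish space $D$ with continuous open maps $s,t\colon D\to X$ such that $s(d)Et(d)$ for all $d$. In inclusions, images and closures we identify $D$ with the relation $\{(s(d),t(d)):d\in D\}$. A \textbf{portion} of $D$ is a nonempty open subset; it is again a link. The link $D^{-1}$ is obtained by exchanging $s$ and $t$. The fiber product $DT=\{(d,d'):t(d)=s(d')\}$ of two links is a link if it is nonempty, and each of its portions contains $D'T'$ for some portions $D',T'$ with $t(D')=s(T')$. Since links take open sets to open sets, for any relation $N$ we have
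\begin{equation}\label{eq:closure}
D\overline N\subseteq\overline{DN},\qquad \overline N\,T\subseteq\overline{NT}.
\end{equation}
Suppose that the edges of a finite tree are oriented and labeled by links. A \textbf{realization} assigns to each edge a point of its link, with matching endpoints. The realizations form a Polish space, and restriction to a subtree is continuous and open, as one sees by adding one leaf at a time.

\begin{lem}\label{lem:shrink}
Let $s,t\colon D\to X$ be continuous maps from a Polish space that send nonempty open sets to non-meager sets. Every comeager subset of $X$ contains a dense $G_\delta$ set $X'$ such that $D'=s^{-1}(X')\cap t^{-1}(X')$ is dense in $D$ and, for open $e\subseteq D$, the set $s(e\cap D')$ equals $s(e)\cap X'$ and is open in $X'$, and likewise for $t$. One $X'$ can serve countably many such $D$.
\end{lem}

\begin{proof}
Preimages of comeager sets under $s$ and $t$ are comeager. If $e$ is open and $C$ is a dense $G_\delta$ set, then $s(e)\setminus s(e\cap t^{-1}(C))$ is meager. Indeed, if it were comeager in a nonempty open set $W$, then a generic point of $e\cap s^{-1}(W)$ would give a contradiction.

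We can therefore choose decreasing dense $G_\delta$ sets $C_n$ such that, for all basic open $e$, the set $s(e)\cap C_0$ is open in $C_0$ and $s(e)\cap C_{n+1}\subseteq s(e\cap t^{-1}(C_n))$, and symmetrically for $t$. Let $X'=\bigcap_nC_n$. For $x\in X'$, each $t^{-1}(C_n)$ is a dense $G_\delta$ in the fiber $s^{-1}(x)$, and hence so is $t^{-1}(X')$.
\end{proof}

From now on we allow links on arbitrary dense $G_\delta$ subsets of $X$. By Lemma~\ref{lem:shrink}, countably many of them restrict to links on a common dense $G_\delta$ set $X'$. We refer to replacing $X$ by $X'$ as \textbf{shrinking} $X$. A restricted link is dense in the original one, as are its fiber products, so shrinking preserves inclusions between closures of links. It also preserves (b), by (F1).

\begin{lem}\label{lem:kernel}
Let $U\subseteq X$ be open and let $\cG$ be a family of subsets of $X^2$. Then either, after shrinking $X$, countably many members of $\cG$ cover $E\cap(U\times X)$, or there is a link $R$ with $s(R)\subseteq U$, no portion of which is contained in a member of $\cG$.
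\end{lem}

\begin{proof}
Write $E\cap(U\times X)$ as the image of a Polish space under a continuous map $(s,t)$. Delete every open set whose image is covered by countably many members of $\cG$ together with sets $M\times X$ and $X\times M$, where $M$ is meager. If nothing remains, the first alternative holds. Otherwise no nonempty relatively open subset of the remaining closed set has such a cover. Applying Lemma~\ref{lem:shrink} to that closed set gives $R$.
\end{proof}

For a link $D$, let $\sim_D$ be the equivalence relation on $s(D)$ generated by $DD^{-1}$. Saturations of open sets under $\sim_D$ are open. A set $N\subseteq X^2$ is \textbf{small for} $D$ if there is no nonempty open $W\subseteq s(D)$ with ${\sim_D}\cap W^2\subseteq N^*$. This is preserved by shrinking. A map $g$ is \textbf{constant along} $D$ if, for some Borel $h$, we have $g(s(d))=h(t(d))$ for comeager many $d\in D$. By (F3), if $g$ is defined on $X$ and countable on classes, then every link has a portion along which $g$ is constant.

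\subsection{Sets without invariant countable uniformizations}

\begin{lem}\label{lem:P}
Let $\cD$ be a countable family of links. For $j\in\N$, let $U_j$ be a nonempty open set and $\cN_j$ a countable family of analytic sets covering $E\cap(U_j\times X)$. Suppose that for every $g$ on $X$ that is countable on classes there is $j$ with the following property: for all $N\in\cN_j$ and all nonempty open $W\subseteq U_j$, there is $D\in\cD$ such that $s(D)$ meets $W$, $g$ is constant along $D$, and $N$ is small for $D$. Then $E$ fails (b).
\end{lem}

\begin{proof}
Suppose that $N$ is small for $D$ and $W\subseteq s(D)$ is nonempty and open. For each $m$ there are open sets $W_1,\dots,W_m\subseteq W$, all meeting a single $\sim_D$-class, such that $W_i\times W_{i'}$ misses $N^*$ for $i\ne i'$. Indeed, given $m$ such sets, the nonempty open set $W_1\cap\bigcap_i[W_i]_{\sim_D}$ contains points $x\sim_Dx'$ with $(x,x')\notin N^*$, and we can replace $W_1$ by neighborhoods of $x$ and $x'$. The images $N(W_i)$ are pairwise disjoint and analytic, so they are contained in pairwise disjoint Borel sets.

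List as $(D_k,N_k,W_k)$, each infinitely often, the triples in which $D_k\in\cD$, $N_k\in\bigcup_j\cN_j$ is small for $D_k$, and $W_k\subseteq s(D_k)$ is a nonempty basic open set. Choose $W_{k,i}\subseteq W_k$ for $i<2^k$ as above, and pairwise disjoint Borel sets $A_{k,i}\supseteq N_k(W_{k,i})$. Give $Y=\prod_k\{i:i<2^k\}$ the product of the uniform measures. Define Borel sets $P_0,H\subseteq X\times Y$ by
\begin{align*}
(x,y)\in P_0&\iff x\in A_{k,y(k)}\text{ for only finitely many }k,\\
(x,y)\in H&\iff\text{for each $j$ with $x\in U_j$ there is $N\in\cN_j$ such that}\\
&\qquad\quad x\in W_{k,y(k)}\text{ for only finitely many $k$ with }N_k=N.
\end{align*}
By the Borel--Cantelli lemma, $P_0$ has conull sections. If $xEx'$ and $(x',y)\in P_0$, then $(x,y)\in H$, as witnessed by any $N\in\cN_j$ containing $(x,x')$. By iterated separation there is therefore an $E$-invariant Borel set $P$ with $P_0\subseteq P\subseteq H$.

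Suppose that $f$ is an invariant countable uniformization of $P$. Let $g(x)=f(x)_0$, take $j$ as in the hypothesis, and let $g$ be continuous on the dense $G_\delta$ set $C$. For $N\in\cN_j$ and $m\in\N$, the set
\[
C_{N,m}=\{x\in C:\exists k\ge m\ (N_k=N\ \&\ x\in W_{k,g(x)(k)})\}
\]
is open in $C$. We claim that it is dense in $U_j$. Given a nonempty open $W\subseteq U_j$, choose $k\ge m$ such that $N_k=N$, $W_k\subseteq W$, and $g$ is constant along $D_k$. The sets $W_{k,i}$ are joined by a realization of a finite tree of $D_k$-edges. A generic nearby realization gives points $x_i\in C\cap W_{k,i}$ at which $g$ has the same value $y$. Then $x_{y(k)}\in C_{N,m}\cap W$.

It follows that $(x,g(x))\notin H$ for a generic $x\in U_j$, a contradiction.
\end{proof}

Call a closed set $N\subseteq X^2$ \textbf{avoidable} if every nonempty open set contains $s(D)$ for some link $D$ such that, for every link $T$, no portion of $DT$ is contained in $N$. Since $N$ is closed, this notion is unaffected by shrinking.

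\begin{prop}\label{prop:avoid}
If $E$ is covered by countably many avoidable closed sets $N_n$, then $E$ fails (b).
\end{prop}

\begin{proof}
Taking countable disjoint unions and shrinking $X$, we obtain links $D_n$ with $s(D_n)=X$ such that $N_n$ contains no portion of any $D_nT$.

Choose $n_l\le l$ and $u_l\in2^l$ so that, for every $n$, every finite binary sequence is extended by some $u_l$ with $n_l=n$. Define equivalence relations $F_n^l$ on $2^l$ recursively by
\[
u\cat i\ F_n^{l+1}\ v\cat j\iff uF_n^lv\ \&\ \bigl(i=j\text{ or }(n=n_l\ \&\ uF^l_nu_l)\bigr).
\]
For $a,b\in2^\N$, put $aF_nb$ iff $a\res l\ F_n^l\ b\res l$ for all $l$. This relation is closed. Its projections are open, since $uF_n^lv$ implies $u\cat c\ F_n\ v\cat c$ for all $c\in2^\N$.

Let $\cT_l$ be the graph whose vertices are the sequences $u\in2^l$ and the pairs $(n,[u]_{F^l_n})$ with $n\le l$, and which has an edge labeled $D_n$ from $u$ to $(n,[u]_{F_n^l})$. Then $\cT_{l+1}$ consists of two copies of $\cT_l$ glued at the vertex $(n_l,[u_l]_{F^l_{n_l}})$, together with new leaves. So each $\cT_l$ is a tree.

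We recursively choose open sets $O_{n,u}\subseteq D_n$, for $u\in2^l$ and $n\le l$, of diameter at most $2^{-l}$, such that:
\begin{enumerate}[label=(\arabic*)]
\item some realization of $\cT_l$ lies in these sets;
\item $\overline{O_{n,u\cat i}}\subseteq O_{n,u}$;
\item if $n=n_l$, $v\in2^l$ and $i<2$, then $s(O_{n,u_l\cat i})\times s(O_{n,v\cat(1-i)})$ misses $N_n$.
\end{enumerate}
At stage $l+1$, the realizations of $\cT_{l+1}$ whose two halves lie in the previous sets form an open set. It is nonempty, since one realization of $\cT_l$ can be used twice. In (3), the path from $u_l\cat i$ to $v\cat(1-i)$ begins with the $D_n$-edge to the glued vertex. Hence every nonempty open set of realizations projects onto a portion of some $D_nT$, and the realizations for which the endpoints of this path are not $N_n$-related form a dense open set. Choose a realization meeting these finitely many requirements, and take small neighborhoods of its coordinates.

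Let $\delta_n(a)$ be the unique point of $\bigcap_{l\ge n}O_{n,a\res l}$. By (1), the point $\pi(a)=s(\delta_n(a))$ does not depend on $n$, and $t\circ\delta_n$ is constant on $F_n$-classes. Let $E'$ and $N_n'$ be the pullbacks of $E$ and $N_n$ under the continuous map $\pi$. Each $F_n$ is then a link for $E'$.

Write $[u]$ for the set of extensions of $u$ in $2^\N$. Let $\cD$ consist of the portions $D=F_n\cap([u]\times[v])$ with $uF_n^{|u|}v$. For such $D$ we have ${\sim_D}=F_n\cap[u]^2$. If $n_l=n$, then $[u_l\cat0]$ and $[u_l\cat1]$ contain $F_n$-related points, but by (3) they have disjoint $N_n'$-images. So $N'_n$ is small for every such portion of $F_n$. Lemma~\ref{lem:P} now applies with $U_j=2^\N$ and $\cN_j=\{N_n':n\in\N\}$. Thus $E'$ fails (b), and by (F1) so does $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:measure}}

The implication (i)$\implies$(ii) is in \cite{KW}. By Proposition~\ref{prop:GH} and (F1), it remains to show that if $E$ satisfies (b), then $E$ is reducible to countable on a non-meager Borel set. The argument involves only countably many links, and we shrink $X$ as needed.

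\medskip\noindent\textbf{Step 1.} By Proposition~\ref{prop:avoid} and Lemma~\ref{lem:kernel}, there is a link $R$ no portion of which has avoidable closure. It has the following property.
\begin{quote}
(A) If $e$ is a portion of $R$ and $D$ is a link with $s(D)\subseteq s(e)$, then there are a portion $D'$ of $D$ and a link $T$ with $s(T)=t(D')$ and $D'T\subseteq\overline e$. Moreover, $(D')^*\subseteq e^*$.
\end{quote}
To see this, let $e'=e\cap s^{-1}(s(D))$, and let the open set $V$ witness that $\overline{e'}$ is not avoidable. Testing with the identity link on $V$ shows that $V$ meets $s(e')=s(D)$. Testing with $D\cap s^{-1}(V)$ then gives $D'$ and $T$.

For the last assertion, let $W\times W'$ be an open rectangle meeting $D'(D')^{-1}$. The open sets $e(W)$ and $e(W')$ are both dense in the nonempty open set $T(D'(W)\cap D'(W'))$. So they intersect, and $W\times W'$ meets $ee^{-1}$.

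\medskip\noindent\textbf{Step 2.} For each basic portion $e$ of $R$, apply Lemma~\ref{lem:kernel} to the open set $s(e)$ and the family of analytic sets that are small for $e$. Suppose that the first alternative always holds. Every $g$ that is countable on classes is constant along some basic portion, so Lemma~\ref{lem:P} shows that (b) fails.

We can therefore fix $e$ and a link $R'$ with $s(R')\subseteq s(e)$, no portion of which is small for $e$. Put $U=s(R')$, $e_0=e\cap s^{-1}(U)$ and ${\sim}={\sim_e}$. Then:
\begin{quote}
(B) For every portion $e'$ of $e_0$ there is a nonempty open $W\subseteq s(e')$ with ${\sim}\cap W^2\subseteq(e')^*$.
\end{quote}
Indeed, (A) gives a portion $D'$ of $R'\cap s^{-1}(s(e'))$ with $(D')^*\subseteq(e')^*$. As $D'$ is not small for $e$, there is $W$ with ${\sim}\cap W^2\subseteq(D')^*$. Necessarily $W\subseteq\overline{s(D')}$, so we may replace $W$ by $W\cap s(D')$.

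\medskip\noindent\textbf{Step 3.} Let $(W_n)$ be a basis for $s(e)$, and define $\varphi\colon s(e)\to2^\N$ by $\varphi(x)=\{n:x\in[W_n]_\sim\}$. This map is Borel and $\sim$-invariant. If $\varphi(x)=\varphi(x')$, then $x'\in\overline{[x]_\sim}$. Shrink $X$ so that $\varphi$ is continuous; by Lemma~\ref{lem:shrink} this only restricts the saturations $[W_n]_\sim$. Then $\varphi$ agrees on any two $e^*$-related points of $s(e)$.

By (A), every link $D$ with $s(D)\subseteq U$ has a portion on which $\varphi\circ s$ is a function of $t$. Apply Lemma~\ref{lem:kernel} to the family of sets $N\subseteq U\times X$ such that $z$ determines $\varphi(x)$ for $(x,z)\in N$. The second alternative is impossible, so after shrinking, $\varphi\res U$ is countable on classes.

\medskip\noindent\textbf{Step 4.} Choose a portion $S$ of the link $e_0e_0^{-1}e_0$ and a map $h$ on $t(S)$ such that $\varphi\circ s=h\circ t$ on $S$. Since $t$ is open, $h$ is continuous. So
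\[
K=\{(x,z)\in U\times t(S):\varphi(x)=h(z)\}
\]
is a closed subset of $U\times t(S)$ containing $S$.

\begin{claim}
Every portion $S_1$ of $S$ is somewhere dense in $K$.
\end{claim}

\begin{proof}
The portion $S_1$ contains $De_1$, where $D$ is a portion of $e_0e_0^{-1}$, $e_1$ is a portion of $e_0$, and $t(D)=s(e_1)$. Applying (A) to $e_1$ and $D^{-1}$ gives a portion $D'$ of $D$ and a link $T$ with $s(T)=s(D')$ and $(D')^{-1}T\subseteq\overline{e_1}$.

In turn, $D'$ contains $e_3e_2^{-1}$ for some portions $e_2,e_3$ of $e_0$ with $t(e_2)=t(e_3)$. Hence $e_3e_3^{-1}\subseteq D'(D')^{-1}$, and by \eqref{eq:closure},
\[
e_3e_3^{-1}T\subseteq D\,\overline{e_1}\subseteq\overline{S_1},\qquad\text{so}\qquad e_3^*\,T\subseteq\overline{S_1}.
\]
By (B), there is a nonempty open $W\subseteq s(e_3)\subseteq s(T)$ with $({\sim}\cap W^2)T\subseteq\overline{S_1}$.

In particular $T\cap(W\times X)\subseteq\overline{S_1}$. So the open set $O=T(W)\cap t(S_1)$ is nonempty, and $\emptyset\ne T\cap(W\times O)\subseteq K$. Given $(x',z)\in K\cap(W\times O)$, choose $x\in W$ with $(x,z)\in T$. Then $\varphi(x')=h(z)=\varphi(x)$, so $x'$ is a limit of points of $W\cap[x]_\sim$. Therefore $(x',z)\in\overline{S_1}$.
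\end{proof}

By the claim, the map $S\to K$ pulls meager sets back to meager sets. Thus $E\cap K$ is non-meager in $K$, and so it is comeager in some nonempty set $K\cap(W\times O)$, with $W\subseteq U$ and $O\subseteq t(S)$ open. The projection $K\to t(S)$ is open, since it sends each set of this form onto $O\cap S([W]_\sim)$.

By (F4), there is a non-meager Borel set $B$ such that, for $z\in B$, the class $[z]_E$ is comeager in the nonempty Polish space $W\cap\varphi^{-1}(h(z))$. So for $z,z'\in B$, the equality $h(z)=h(z')$ implies $zEz'$. Also $h(z)\in\varphi([z]_E\cap U)$, so $h$ is countable on classes. By (F2), $E$ is reducible to countable on $B$. This completes the proof of Theorem~\ref{thm:measure}.\qed

\section{$K_\sigma$ sections and turbulence}\label{sec:Ksigma}

\subsection{Relations classifiable by countable structures}

We prove the first assertion of Theorem~\ref{thm:Ksigma}. By (F1) and (F5), we may assume that $E$ is induced by a Borel action of $S_\infty$. Let $P$ be an invariant Borel set with nonempty $K_\sigma$ sections. By \cite[35.46]{Ke95}, $P_x=\bigcup_nK_n(x)$ for Borel maps $K_n$ into the space of compact subsets of $Y$.

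For an injective finite sequence $u$ from $\N$, let $O_u=\{g\in S_\infty:\forall i<|u|\ g(u_i)=i\}$. These sets form a basis, and $O_uh=O_{h^{-1}u}$ for $h\in S_\infty$. Put
\[
K_{n,u}(x)=\{y:y\in K_n(g\cdot x)\text{ for comeager many }g\in O_u\}.
\]
For comeager many $g\in O_u$, the compact set $K_n(g\cdot x)\subseteq P_x$ contains a given countable dense subset of $K_{n,u}(x)$, and hence contains its closure. So $K_{n,u}(x)$ is a compact subset of $P_x$. By the Baire category theorem, every point of $P_x$ lies in some $K_{n,u}(x)$. The maps $K_{n,u}$ are Borel by \cite[16.1, 28.8]{Ke95}.

Since $K_{n,u}(h\cdot x)=K_{n,h^{-1}u}(x)$, the countable family $\{K_{n,u}(x)\}_{n,u}$ depends only on $[x]_E$. Applying a fixed Borel selector for compact sets to its nonempty members gives an invariant countable uniformization of $P$.

\subsection{Turbulent actions}

The second assertion of Theorem~\ref{thm:Ksigma} follows from (F1), (F6) and the next result.

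\begin{prop}\label{prop:turb}
Let $E$ be a Borel equivalence relation induced by a turbulent action of $G$ on $X$. Then $E$ fails (c) and (d).
\end{prop}

\begin{proof}
By the Kuratowski--Ulam theorem, $E$ is covered by an increasing sequence of closed, symmetric, nowhere dense sets $N_l$. Fix a countable dense subgroup $\Gamma\le G$ and a point $x_0$ such that $N_l(\gamma x_0)$ is nowhere dense for all $l$ and all $\gamma\in\Gamma$. Let $(V_l)$ be a decreasing basis of symmetric open neighborhoods of $1_G$.

We construct finite sets $\Gamma_l\subseteq\Gamma$ and open sets $U_l\ni x_0$, starting from $\Gamma_0=\{1\}$ and $U_0=X$. At stage $l$, put
\[
V=\bigcap_{\gamma\in\Gamma_l}\gamma^{-1}V_l\gamma,\qquad N=\{(x,x'):\exists\gamma,\gamma'\in\Gamma_l\ (\gamma x,\gamma'x')\in N_l\}.
\]
We find $g_{l,0}=1,g_{l,1},\dots,g_{l,L_l}\in\Gamma$ with $g_{l,i}x_0\in U_l$ and $g_{l,i+1}g_{l,i}^{-1}\in V$. The points $g_{l,i}x_0$ will be divided into consecutive nonempty blocks, numbered $0,\dots,l$, so that points in blocks whose numbers differ by at least $2$ are not $N$-related.

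Block $0$ is $\{x_0\}$. Let $B_j$ be the union of the blocks up to $j$, with $B_{-1}=\emptyset$, and suppose that the last point $p$ of block $j$ lies outside $N(B_{j-1})$. The local orbit $O(p,U_l\setminus N(B_{j-1}),V)$ is somewhere dense, so it contains a point outside the closed nowhere dense set $N(B_j)$. After a small perturbation, the steps leading to that point lie in $\Gamma$. The points visited after $p$ form block $j+1$.

Let $h_l(i)$ be the number of the block of $g_{l,i}x_0$, and put $\Gamma_{l+1}=\{\gamma g_{l,i}:\gamma\in\Gamma_l,\ i\le L_l\}$. Choose $U_{l+1}\ni x_0$ so small that $\overline{g_{l,i}U_{l+1}}\subseteq U_l$, that $\gamma U_{l+1}$ has diameter less than $2^{-l}$ for $\gamma\in\Gamma_{l+1}$, and that $g_{l,i}U_{l+1}\times g_{l,i'}U_{l+1}$ misses $N$ whenever $|h_l(i)-h_l(i')|\ge2$.

For $a\in A=\prod_l\{0,\dots,L_l\}$, put
\[
\pi(a)=\lim_l\,g_{0,a(0)}\cdots g_{l,a(l)}x_0,\qquad H(a)=(h_l(a(l)))_{l\in\N}.
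\]
Then $\pi$ is continuous, and:
\begin{enumerate}[label=(\arabic*)]
\item if $\pi(a)E\pi(b)$, then $H(a)-H(b)$ is bounded;
\item if $a$ and $b$ differ only at $l$, and there by $1$, then $\pi(b)\in V_l\,\pi(a)$.
\end{enumerate}

Let $\tau$ be the topology on $A$ with basic sets
\[
[u,k]=\{a\supseteq u:\forall l\ge|u|\ H(a)(l)\le k(l)\},
\]
where $k\in\N^\N$ tends to infinity. These sets are nonempty and compact in the product topology, so $\tau$ is Baire. It refines the product topology, so Borel sets have the $\tau$-Baire property. Permuting the values of finitely many coordinates is a $\tau$-homeomorphism.

\begin{claim}\label{claim:const}
If $f\colon X\to Y^\N$ is Borel and $\{f(x)_n\}_n$ depends only on $[x]_E$, then some $y_0\in Y$ belongs to $\{f(\pi(a))_n\}_n$ for a $\tau$-non-meager set of $a$.
\end{claim}

\begin{proof}
For each $a$, the map $g\mapsto f(g\pi(a))_0$ has countable range, so it is constant on a comeager subset of some basic open set $O\subseteq G$. For some $O$, the Borel set $A_O$ of those $a$ for which this happens is $\tau$-comeager in a set $[u,k]$. Let $y(a)$ be the constant value; this is a Borel function on $A_O$. Extending $u$, we may assume that $O'V_{|u|}\subseteq O$ for some nonempty open $O'\subseteq O$. Then $y(a)=y(b)$ whenever $a,b\in A_O$ are as in (2) with $l\geq|u|$.

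Let $C$ be the set of $a\in[u,k]$ all of whose finite modifications in $[u,k]$ belong to $A_O$. It is $\tau$-comeager in $[u,k]$. Since each $h_l$ is monotone, any two points of $C$ that differ finitely are joined within $C$ by steps as in (2), so they have the same value of $y$. Any two non-meager Borel subsets of $C$ contain points that differ finitely. Hence $y$ is constant on a $\tau$-comeager subset of $[u,k]$.
\end{proof}

For (d), let $Y=\N^\N$ and $P_a=\{y:y-H(a)\text{ is bounded}\}$. This set is nonempty and $K_\sigma$. For each $y$ and $m$, the set $\{a:\forall l\ |y(l)-H(a)(l)|\le m\}$ is $\tau$-closed and nowhere dense, because $h_l$ takes all the values $0,\dots,l$.

For (c), let $Y$ be the Polish space of nondecreasing unbounded elements of $\N^\N$, and let
\[
P_a=\{y:H(a)\text{ is bounded, or }H(a)-y\text{ is unbounded above}\}.
\]
This set is comeager. For each $y$ and for $\tau$-comeager many $a$, the sequence $H(a)$ is unbounded and eventually at most $y$.

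In both cases $\{a:y\in P_a\}$ is $\tau$-meager for every $y$, and by (1) the set $P$ is invariant for the pullback of $E$. Use (F1) to obtain an $E$-invariant set $Q$ with $Q_{\pi(a)}=P_a$. By Claim~\ref{claim:const}, $Q$ has no invariant countable uniformization.
\end{proof}

\section{The dichotomy for $\E_0^\N$}\label{sec:dichotomy}

\subsection{Passing to an invariant set}

Let $E$ on $X$ be a Borel equivalence relation that is not reducible to countable on any non-meager Borel set, as in Proposition~\ref{prop:GH}. Let $r\colon X\to Z$ be a Borel reduction of $E$ to the orbit equivalence relation $E_G$ of a Borel action of a Polish group $G$. Put $p(g,x)=g\cdot r(x)$, and call a Borel subset of $Z$ \textbf{negligible} if its preimage under $p$ is meager in $G\times X$.

\begin{lem}\label{lem:orbit}
There is an invariant Borel set $Z_1\subseteq Z$ with negligible complement such that $E_G\res Z_1\le_BE$. Moreover, $E_G$ is not reducible to countable on any non-negligible invariant Borel subset of $Z_1$.
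\end{lem}

\begin{proof}
The negligible sets form a $\sigma$-ideal with the countable chain condition. So every analytic set agrees with a Borel set outside a negligible set \cite[29.13]{Ke95}. By Jankov--von Neumann uniformization, $p$ therefore has a Borel right inverse on a Borel set $Z_0$ with negligible complement.

Let $Z_1=\{z:g\cdot z\in Z_0\text{ for comeager many }g\}$. Its complement is negligible by the Kuratowski--Ulam theorem. By category uniformization there is a Borel map $z\mapsto g_z$ on $Z_1$ with $g_z\cdot z\in Z_0$. The $X$-coordinate of the right inverse at $g_z\cdot z$ is the required reduction. The last assertion holds because an invariant Borel set is negligible iff its preimage under $r$ is meager.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E3}}

It is well known that $\E_0^\N$ is not reducible to countable, so the alternatives are exclusive. Suppose that (1) fails. By Proposition~\ref{prop:GH} and (F5), we may work in the setting above, with $G=S_\infty$ and $Z$ the space of well-founded extensional structures on $\N$ of rank at most $\alpha$. It suffices to reduce $\E_0^\N$ to isomorphism on $Z_1$. Below, \emph{formula} means $L_{\omega_1\omega}$-formula, and a \emph{generic} structure is one outside a suitable negligible invariant set.

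\medskip\noindent\textbf{Step 1: a countable basis of formulas.} For a formula $\phi$ and a tuple $\bar n$ from $\N$, let $[\phi(\bar n)]=\{w\in G\times X:p(w)\models\phi(\bar n)\}$. Translating the first coordinate of $w$ shows that whether this set is meager depends only on $\phi$ and the equality pattern of $\bar n$.

Fix $\bar n$ and a nonempty basic open set $O\subseteq G\times X$. Consider the formulas $\phi$ that imply the equality pattern of $\bar n$ and for which $[\phi(\bar n)]$ is comeager in $O$. They are closed under countable conjunctions. So for one of them, $\beta_{O,\bar n}$, the set $[\beta_{O,\bar n}(\bar n)]$ is least modulo meager sets. Then $\beta_{O,\bar n}$ implies each of the others in a generic structure.

Let $\cB$ consist of the formulas $\beta_{O,\bar n}$ and the equalities between variables. By the Baire property, \emph{every formula is equivalent, in a generic structure, to a disjunction of members of $\cB$}.

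\medskip\noindent\textbf{Step 2: closure operators.} Let $M$ be a structure and $A\subseteq M$ finite. A \emph{$\cB$-set over $A$} is a subset of $M$ defined by a member of $\cB$ with parameters from $A$. Define recursively:
\begin{itemize}
\item $\cI_\xi$ is the ideal consisting of the finite sets and the subsets of the sets $C_\eta(A)$, for $\eta<\xi$ and $A$ finite;
\item $C_\xi(A)$ is the union of the $\cB$-sets over $A$ that belong to $\cI_\xi$.
\end{itemize}
For countable $\xi$, the relations ``$v\in C_\xi(\bar u)$'' are expressed by formulas, and they increase with $\xi$. By the countable chain condition, there is a countable $\xi$ such that $C_\xi=C_{\xi+1}$ in a generic structure. Write $\acl=C_0$, $\cl=C_\xi$ and $\cI=\cI_{\xi+1}$. Extend $\acl$ to infinite sets by taking the union over finite subsets.

Fix a countable fragment $F$ containing $\cB$, a sentence defining $Z_1$ \cite[16.8]{Ke95}, and formulas expressing
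\begin{itemize}
\item ``$v$ has rank $\eta$'', for $\eta\le\alpha$;
\item ``$v\in\acl(\bar u)$'' and ``$v\in\cl(\bar u)$'';
\item ``$v\in\acl(B_0\cup\dots\cup B_k)$'', where the $B_i$ are given $\cB$-sets over $\bar u$.
\end{itemize}
From now on \emph{definable} means definable in $F$.

Suppose that $M=\acl(\bar a)$ for a finite tuple $\bar a$. Then the $F$-type of $\bar a$ determines $M$. Indeed, if $M'=\acl(\bar a')$ and $\bar a'$ has the same type, K\"onig's lemma gives an $F$-elementary embedding $M\to M'$ sending $\bar a$ to $\bar a'$. It is onto, since it preserves the size of each finite definable set. By (F2) and Lemma~\ref{lem:orbit}, such structures form a negligible set.

We may therefore fix $M\in Z_1$ such that:
\begin{itemize}
\item $\acl(A)\ne M$ for all finite $A$;
\item every set definable over $A$ is a union of $\cB$-sets over $A$;
\item $C_\xi=C_{\xi+1}$ in $M$.
\end{itemize}
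In particular, if $(\cJ,c)$ is $(\cI_0,\acl)$ or $(\cI,\cl)$, then every member of $\cJ$ that is definable over $A$ is contained in $c(A)$.

\begin{claim}\label{claim:neumann}
Let $(\cJ,c)$ be $(\cI_0,\acl)$ or $(\cI,\cl)$, and let $A$ be finite.
\begin{enumerate}[label=(\roman*)]
\item If $v\in c(A)$, then $c(A,v)=c(A)$.
\item Suppose that a set $\Phi\subseteq M^m$ is definable over $A$ and contains a tuple with no entry in $c(A)$. Then for each $J\in\cJ$ it contains a tuple with no entry in $J$.
\end{enumerate}
\end{claim}

\begin{proof}
For $\acl$, part (i) holds because a union of finitely many finite sets of a given size is finite and is defined by a formula of $F$. For $\cl$, we show by induction on $\eta\le\xi+1$ that
\begin{equation}\label{eq:union}
J\in\cI_\eta\implies\textstyle\bigcup_{v\in J}\cl(A,v)\in\cI\quad\text{for all finite }A.
\end{equation}
This is clear for finite $J$. Otherwise $J\subseteq C_\zeta(A')$ for some $\zeta<\eta$ and some finite $A'\supseteq A$. Let $B\in\cI_\zeta$ be a $\cB$-set over $A'$. The set $\bigcup_{v\in B}\cl(A',v)$ is definable over $A'$ and belongs to $\cI$ by induction, so it is contained in $\cl(A')$. Taking the union over $B$ proves \eqref{eq:union}. The case $\zeta=\xi$ also proves (i).

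We prove (ii) by induction on $m$. Let $\bar v\in\Phi$ have no entry in $c(A)$. After reordering, $c(A,v_1)$ is minimal among the sets $c(A,v_i)$. Let $I=\{i:v_i\in c(A,v_1)\}$. By (i) and minimality, $v_1\in c(A,v_i)$ for $i\in I$. Shrink $\Phi$ so that every $\bar w\in\Phi$ satisfies:
\begin{itemize}
\item $w_i\in c(A,w_1)$ iff $i\in I$;
\item $w_1\in c(A,w_i)$ for $i\in I$.
\end{itemize}
When $c=\acl$, require also that the second condition be witnessed by the same formulas as for $\bar v$, with the same finite numbers of solutions.

The first entries of those $\bar w\in\Phi$ with $w_i\in J$ for some $i\in I$ form a set in $\cJ$. This follows from \eqref{eq:union} for $\cl$ and by counting for $\acl$. The set of all first entries is definable over $A$ and contains $v_1$, so it is not in $\cJ$. Hence some $\bar w\in\Phi$ has $w_i\notin J$ for all $i\in I$. Its remaining entries lie outside $c(A,w_1)=c(A\cup\{w_i:i\in I\})$, and the induction hypothesis applies to them.
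\end{proof}

\medskip\noindent\textbf{Step 3: graded sets.} We define a finite set $A$ and operators $c_k$ on finite subsets of $M$.

\emph{Case 1: $M\in\cI$.} Let $\eta$ be least such that $\acl(C_\eta(A))=M$ for some finite $A$, and fix such an $A$. List the $\cB$-sets over $A$ that belong to $\cI_\eta$ as $B_0,B_1,\dots$, and put $D_k=\acl(A\cup B_0\cup\dots\cup B_k)$. The sets $D_k$ are increasing, $\acl$-closed and definable over $A$, and they cover $M$. Each is a proper subset of $M$, by the minimality of $\eta$ and the choice of $M$. Put $c_k(S)=D_k$ for every $S$.

\emph{Case 2: $M\notin\cI$.} Put $A=\emptyset$ and $c_k=\cl$.

A \textbf{graded set} is a finite set $S$ with $A\subseteq S\subseteq M$, in which each element has a \textbf{level} in $\N$, subject to the following condition. Writing $S_k$ for the set of elements of level at most $k$, we require that $S_k\subseteq c_k(S_k)$ and that no element of level $k+1$ lies in $c_k(S_k)$. In Case 1 this says that the level of $a$ is $\min\{k:a\in D_k\}$. Being graded with given levels is a definable condition over $A$. Let $\rho_k$ be the least rank of an element outside $c_k(\emptyset)$.

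\begin{claim}\label{claim:graded}
Let $S$ be graded and $k\in\N$.
\begin{enumerate}[label=(\roman*)]
\item Any element of $M$ can be added to $S$ without changing the existing levels.
\item Every element of $S$ of rank less than $\rho_k$ has level at most $k$. An element of rank $\rho_k$ can be added at a level greater than $k$.
\item Let $\theta$ be a formula of $F$ over $A$ that is true of $S$. Then there are a graded set $S'$ and level-preserving injections $j^0,j^1\colon S\to S'$ such that $\theta$ is true of both images, both maps are the identity on $S_k$, and $j^0(S)\cap j^1(S)=S_k$.
\end{enumerate}
\end{claim}

\begin{proof}
In Case 1, parts (i) and (ii) are clear. In Case 2, give a new element $w$ the least level $m$ such that $w\in\cl(S_m)$; by Claim~\ref{claim:neumann}(i) this changes no closure. If there is no such $m$, give $w$ any level above all the existing ones. This proves (i). Elements of rank less than $\rho_k$ lie in $\cl(\emptyset)$, so they have level $0$. The elements of rank $\rho_k$ form a definable set that is not contained in $\cl(\emptyset)$, so one of them lies outside $\cl(S)$. This proves (ii).

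For (iii), we may assume that $\theta$ says that the tuple is injective and graded with the given levels. In Case 1, the elements of level greater than $k$ lie outside $D_k\supseteq\acl(S_k)$. Let $j^0$ be the identity, and obtain $j^1$ from Claim~\ref{claim:neumann}(ii) with $J=S$.

In Case 2 we proceed level by level. Suppose that $j^0,j^1$ are defined on $S_m$, where $m\ge k$, and that each extends to a solution of $\theta$. The extendable choices of $j^i$ on level $m+1$ form a nonempty set definable over $j^i(S_m)$, and all their entries lie outside $\cl(j^i(S_m))$. By Claim~\ref{claim:neumann}(ii), we can choose $j^0$ on this level to avoid $J=\cl(j^0(S_m)\cup j^1(S_m))$, and then $j^1$ to avoid $J\cup j^0(S_{m+1})$. The union of the two final images is graded.
\end{proof}

\medskip\noindent\textbf{Step 4: the reduction.} Fix $\kappa\colon\N\to\N$ taking each value infinitely often. Identify $\E_0^\N$ with the relation on $2^\N$ of agreeing on almost all of $\kappa^{-1}(k)$, for every $k$. Enumerate $F$, taking $\neg$, $\bigvee$ and $\exists$ as primitive.

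We construct graded sets $S^l$ and formulas $\theta_l$ over $A$ true of them, starting with $S^0=A$. Given $S^l$ and $\theta_l$, apply Claim~\ref{claim:graded}(iii) with $k=\kappa(l)$ to obtain $j^0_l$ and $j^1_l$. Let $T=j_l^0(S^l)\cup j_l^1(S^l)$. Extend $T$ to a graded set $S^{l+1}$ containing:
\begin{enumerate}[label=(\arabic*)]
\item an element of rank $\rho_l$ and level greater than $l$;
\item for any two distinct elements of $T$, a member of exactly one of them;
\item witnesses for all true instances, over $T$, of the existential formulas among the first $l$ formulas.
\end{enumerate}
Let $\theta_{l+1}$ record $\theta_l$ for both images, the atomic diagram of $S^{l+1}$, the ranks of its elements, the truth values of the first $l$ formulas on its tuples, and a true disjunct for each true instance of a disjunction among these formulas.

For $t\in2^\N$, let $M_t$ be the direct limit of the sets $S^l$ along the maps $j_l^{t(l)}$. For a formula of $F$ and a tuple from $M_t$, the truth value in $M$ at the representatives of the tuple in $S^l$ is eventually constant. By induction on formulas, this is the truth value in $M_t$. Thus ranks are preserved, and enumerating the direct limit gives a Borel map $t\mapsto M_t\in Z_1$.

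Suppose that $t$ and $t'$ agree at almost all $l$ with $\kappa(l)<k$. Then $j_l^{t(l)}$ and $j_l^{t'(l)}$ agree on the levels up to $k$ for all large $l$. This gives a canonical isomorphism $\iota_k$ between the parts of $M_t$ and $M_{t'}$ of level at most $k$. If $t\,\E_0^\N\,t'$, then all the $\iota_k$ exist and they are compatible, so $M_t\cong M_{t'}$.

Conversely, suppose that $\iota\colon M_t\cong M_{t'}$, and that $k$ is least such that $t$ and $t'$ differ infinitely often on $\kappa^{-1}(k)$. Then $\iota_k$ exists. By Claim~\ref{claim:graded}(ii), it is defined on all the elements of rank less than $\rho_k$. These elements form a well-founded extensional structure, which is rigid, so $\iota$ and $\iota_k$ agree on them.

By (1), there is $a\in M_t$ of rank $\rho_k$ and level greater than $k$. Choose a large $l$ with $\kappa(l)=k$ and $t(l)\neq t'(l)$, such that $a$ and $\iota(a)$ are both represented in $S^l$. Their representatives in $S^{l+1}$ lie in different copies of $S^l$, and the first is not in the common part, so they are distinct. By (2), some $z\in S^{l+1}$ is a member of exactly one of them. Since $z$ has rank less than $\rho_k$, it represents an element $z_t$ of $M_t$ and the element $\iota_k(z_t)=\iota(z_t)$ of $M_{t'}$. This contradicts the fact that $\iota$ preserves membership, and completes the proof of Theorem~\ref{thm:E3}.\qed

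\subsection{Proof of Corollary~\ref{cor:basis}}

By Proposition~\ref{prop:GH} and Lemma~\ref{lem:orbit}, there is a Borel orbit equivalence relation $E'\le_BE$ that is not reducible to countable. Apply (F6) to $E'$. If $E'$ is classifiable by countable structures, apply Theorem~\ref{thm:E3}.\qed

\section{Proof of Theorem~\ref{thm:category}}\label{sec:category}

By Theorem~\ref{thm:measure}, we only need to show that (c) fails when (a) does. By (F1), Corollary~\ref{cor:basis} and Proposition~\ref{prop:turb}, it suffices to prove the following.

\begin{prop}
$\E_1$ and $\E_0^\N$ fail (c).
\end{prop}

\begin{proof}
Regard $2^\N$ as a group under coordinatewise addition, with its Haar measure. Fix an $\E_0$-invariant dense $G_\delta$ null set $B\subseteq2^\N$.

For $\E_1$, let $P_x=\{y:x_n+y\in B\text{ for infinitely many }n\}$. This set is invariant and comeager. Suppose that $f$ is an invariant countable uniformization of $P$. For each $n$, the set $\{f(x)_i\}_i$ is enumerated by a Borel function of $(x_m)_{m>n}$. By Fubini's theorem, almost every $x$ satisfies $x_n+f(x)_i\notin B$ for all $n$ and $i$, a contradiction.

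For $\E_0^\N$, let $P_x=\{y:\forall n\ (x_n+y\in B)\}$, which is again invariant and comeager. The relation $\E_0^\N$ is induced by $G=\Gamma^\N$, where $\Gamma$ is the discrete group of eventually zero sequences. Let $G_k$ be the open subgroup of elements that vanish in the first $k$ coordinates. Suppose that $f$ is an invariant countable uniformization of $P$. For each $x$, the map $g\mapsto f(g+x)_0$ is constant on a comeager subset of some coset of some $G_k$. Fix $k$ and a coset for which this holds on a Borel set $Z$ of positive measure, and let $y(x)\in P_x$ be the constant value.

Both $Z$ and $y$ are $G_k$-invariant. By the zero-one law they agree almost everywhere with a set and a function depending only on $(x_n)_{n<k}$. By Fubini's theorem, $x_k+y(x)\notin B$ for almost every $x\in Z$, a contradiction.
\end{proof}

The argument for $\E_1$, together with its category dual, also shows that neither of the two sets in \cite[Problem 5.3]{KW} has an invariant countable uniformization.

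\end{document}
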